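\documentclass[12pt]{amsart}

\usepackage[text={440pt,575pt},headheight=9pt,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathptmx}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{example}[definition]{Example}
\newtheorem{problem}[definition]{Problem}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ak}{\mathfrak{a}}
\newcommand{\pk}{\mathfrak{p}}
\newcommand{\qk}{\mathfrak{q}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Inc}{Inc}
\DeclareMathOperator{\cl}{cl}

\title{Equivariant bases of radical well-mixed ideals}
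\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Hrushovski's conjecture that a finitely generated difference algebra over a difference field satisfies the ascending chain condition on radical well-mixed ideals. In particular, such an algebra has only finitely many minimal prime difference ideals. The proof applies well-partial-order and local-global arguments to invariant prime ideals. It gives a stronger theorem, in which the variables have any fixed number of additional indices permuted by the infinite symmetric group. We also show that the conjecture fails for two commuting endomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{difference ring} is a commutative ring $R$ with an endomorphism $\sigma$. Four classes of ideals of $R$ play a role in difference algebra, each contained in the next:
\[
\text{perfect}\ \Rightarrow\ \text{radical well-mixed}\ \Rightarrow\ \text{well-mixed}\ \Rightarrow\ \text{difference ideal}.
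\]
A difference ideal is an ideal $\ak$ with $\sigma(\ak)\subseteq\ak$. It is well-mixed if $ab\in\ak$ implies $a\sigma(b)\in\ak$. The radical well-mixed ideals are the intersections of prime difference ideals, and the perfect ideals are the intersections of those primes $\pk$ for which $\sigma^{-1}(\pk)=\pk$. Perfect ideals describe solutions of difference equations in fields. By the Ritt--Raudenbush basis theorem \cite{RR,Co}, they satisfy the ascending chain condition in every finitely generated difference algebra over a difference field. Well-mixed ideals also record specializations of solutions, and they are basic to Hrushovski's theory of difference schemes \cite{Hr}.

The purpose of this paper is to extend the basis theorem to the second class in the list.
\medskip

\noindent{\bf Conjecture} (Hrushovski \cite[Section 4.6]{Hr}; see also \cite{Wa1,Wa2}){\bf .}
In a finitely generated difference algebra over a difference field, every ascending chain of radical well-mixed ideals is eventually constant.
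\medskip

Hrushovski obtained this conclusion under additional hypotheses on the algebra. Levin \cite{Le} showed that the word ``radical'' cannot be dropped. Wang proved the conjecture for ideals generated by monomials \cite{Wa1} and by binomials \cite{Wa2}, and Wibmer \cite{Wi} proved that the coordinate ring of an affine difference algebraic group has finitely many minimal prime difference ideals. To our knowledge, the general case has remained open.

Related finiteness questions appear in the work of Le and R\"omer \cite{LR} on lattices in $\ZZ^{(\NN^d\times[c])}$ that are invariant under the infinite symmetric group $\Sym$. They prove finiteness of an invariant object without appealing to Noetherianity of the ambient polynomial ring. Higman's lemma shows that the minimal elements of the object form finitely many orbits, and local-global results connect the object with its truncations. The situation of the conjecture is similar, because difference polynomial rings are not Noetherian up to the action of $\sigma$. We work with invariant prime ideals, and we include their action of the symmetric group in the picture.

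Let $\NN$ be the set of positive integers and $[c]=\{1,\dots,c\}$. Fix $c\ge1$ and $d\ge0$, and consider
\[
R=k[x_{t,j}\mid t\in\NN,\ j\in\NN^d\times[c]].
\]
The endomorphism $\sigma$ acts on $k$ and raises the index $t$ by one, while $\Sym$ acts diagonally on $\NN^d$. Our main result is the following.
\medskip

\noindent{\bf Theorem \ref{main}.}
Let $k$ be a Noetherian ring on which $\sigma$ is an automorphism. Then the intersections of prime ideals of $R$ that are invariant under $\sigma$ and $\Sym$ satisfy the ascending chain condition. Each of them is a finite intersection of such primes.
\medskip

The case $d=0$, together with a descent argument for the base field, settles the conjecture.
\medskip

\noindent{\bf Corollary \ref{Hrushovski}.}
Hrushovski's conjecture holds over every difference field. It also holds over $\ZZ$, and over every Noetherian ring with an automorphism.
\medskip

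The proof has two parts. The first is a minimal-element argument that, like \cite[Lemma 4.13]{LR}, rests on a well-partial-order. It shows that a reflexive prime is generated by finitely many orbits once a single orbit $h,\sigma(h),\sigma^2(h),\dots$ is inverted (see Theorem \ref{generic}). For $d=0$, this generation statement is the classical theory of characteristic sets \cite{Co}. For lattice ideals it corresponds to the finiteness of equivariant generating sets \cite{HM}, \cite[Theorem 5.1]{LR}. It suffices for perfect ideals, but not for the conjecture: a prime difference ideal may avoid $h$ and still contain $\sigma^t(h)$, with no bound on $t$.

The second part removes this obstacle. A local-global result shows that, on a suitable quotient of $R$, the map $\sigma$ is a base change of a map between two consecutive truncations, and is therefore flat on an open set (see Proposition \ref{local-global}). Going-down then replaces a prime difference ideal by a smaller one for which the first bad $t$ is larger (see Lemma \ref{going-down}). The Noetherian induction that combines the two parts follows Ritt and Raudenbush.

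Theorem \ref{main} also gives a chain condition for $\Sym$-invariant primes with any number of unbounded indices (see Corollary \ref{Sym-primes}). In the opposite direction, a lattice without a finite equivariant Markov basis shows that the conjecture is false for two commuting endomorphisms (see Theorem \ref{two-shifts}).

Here is the plan. Section \ref{sec-bases} introduces the relevant bases and reduces the problem to prime ideals. Section \ref{sec-generic} contains the well-partial-order argument. The main theorem and its consequences are proved in Section \ref{sec-finite}, and Section \ref{sec-two} treats two commuting endomorphisms.

\section{Bases of invariant ideals}
\label{sec-bases}

This section sets up the language for an arbitrary monoid of endomorphisms. We describe the radical well-mixed ideals, compare their bases with bases of lattices, and end with a finiteness criterion that involves only prime ideals.

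All rings are commutative with identity. Let a monoid $\Pi$ act on a ring $R$ by ring endomorphisms. For $\B\subseteq R$, write $[\B]_\Pi$ for the ideal generated by $\Pi(\B)=\{\pi(f)\mid\pi\in\Pi,\ f\in\B\}$. For $h\in R$, write $\Sigma_\Pi(h)$ for the multiplicative set generated by $\Pi(h)$.

\begin{definition}
An ideal $\ak\subseteq R$ is
\begin{enumerate}
\item \emph{invariant} if $\pi(\ak)\subseteq\ak$ for all $\pi\in\Pi$;
\item \emph{reflexive} if $\pi^{-1}(\ak)=\ak$ for all $\pi\in\Pi$;
\item \emph{well-mixed} if $ab\in\ak$ implies $a\pi(b)\in\ak$ for all $\pi\in\Pi$.
\end{enumerate}
\end{definition}

When $\Pi$ is generated by one endomorphism $\sigma$, the invariant and well-mixed ideals are the difference ideals and well-mixed ideals of the introduction. The next lemma is standard in that case.

\begin{lemma}
\label{mixed}
An ideal is radical and well-mixed if and only if it is an intersection of invariant primes. Here the empty intersection is $R$.
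\end{lemma}

\begin{proof}
An invariant prime is radical and well-mixed, and both properties pass to intersections. Conversely, let $\ak$ be radical and well-mixed, and let $\pk$ be a minimal prime over $\ak$. The localization of $R/\ak$ at $\pk$ is a field. So for each $b\in\pk$ there is $a\notin\pk$ with $ab\in\ak$. Then $a\pi(b)\in\ak\subseteq\pk$, whence $\pi(b)\in\pk$. Thus all minimal primes over $\ak$ are invariant, and $\ak$ is their intersection.
\end{proof}

For $\B\subseteq R$, let $\cl(\B)$ be the intersection of all invariant primes containing $\B$. By Lemma \ref{mixed}, this is the smallest radical well-mixed ideal containing $\B$. A directed union of radical well-mixed ideals is again radical and well-mixed. Consequently,
\begin{equation}
\label{finitary}
\cl(\B)=\bigcup\{\cl(\B')\mid \B'\subseteq\B\text{ finite}\}.
\end{equation}

\begin{definition}
Let $\ak$ be a radical well-mixed ideal and $\pk$ an invariant prime.
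\begin{enumerate}
\item A subset $\B\subseteq\ak$ is a \emph{basis} of $\ak$ if $\ak=\cl(\B)$.
\item A pair $(\B,h)$ with $\B\subseteq\pk$ finite and $h\in R\setminus\pk$ \emph{determines} $\pk$ if every invariant prime $\qk$ with $\B\subseteq\qk$ and $h\notin\qk$ contains $\pk$.
\end{enumerate}
\end{definition}

\begin{example}
\label{lattices}
Let $\Pi$ act on a set $I$ by injective maps, and let $\pk\subseteq K[x_i\mid i\in I]$ be the prime lattice ideal of an invariant saturated lattice $L\subseteq\ZZ^{(I)}$, where $K$ is a field. Let $\B$ be the set of binomials attached to a subset of $L$. By \cite[Proposition 2.4]{LR}, this subset is an equivariant Markov basis if and only if $[\B]_\Pi=\pk$. It is an equivariant generating set if and only if this equality holds after all variables are inverted.

Suppose that $\B$ is finite and comes from an equivariant generating set. If $\Pi$ is a group with finitely many orbits on $I$, then $(\B,h)$ determines $\pk$, where $h$ is a product of one variable from each orbit. This is because an invariant prime that avoids $h$ avoids every variable. The argument breaks down for the shift $x_t\mapsto x_{t+1}$, since the invariant prime $\langle x_t,x_{t+1},\dots\rangle$ avoids $x_1$ for every $t\ge2$.
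\end{example}

In these terms, Hrushovski's conjecture is an instance of the following question.

\begin{problem}
\label{problem}
For which actions does every radical well-mixed ideal have a finite basis?
\end{problem}

The criterion below is the usual Ritt--Raudenbush induction.

\begin{proposition}
\label{criterion}
The following are equivalent:
\begin{enumerate}
\item every ascending chain of radical well-mixed ideals is eventually constant;
\item every radical well-mixed ideal has a finite basis;
\item if $\pk$ is an invariant prime and every radical well-mixed ideal strictly containing $\pk$ has a finite basis, then some pair $(\B,h)$ determines $\pk$.
\end{enumerate}
When they hold, every radical well-mixed ideal is a finite intersection of invariant primes.
\end{proposition}

\begin{proof}
The equivalence of (i) and (ii) follows from \eqref{finitary}. For (ii) $\Rightarrow$ (iii), take a finite basis $\B$ of $\pk$ and $h=1$.

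(iii) $\Rightarrow$ (ii): Suppose that (ii) fails. By Zorn's lemma, there is a radical well-mixed ideal $\pk$ that is maximal among those without a finite basis. Clearly $\pk\ne R$. For any $a\notin\pk$, maximality and \eqref{finitary} give a finite set $\B_a\subseteq\pk$ with
\[
\cl(\pk\cup\{a\})=\cl(\B_a\cup\{a\}).
\]
Assume that $ab\in\pk$ with $a,b\notin\pk$. An invariant prime containing $\B_a\cup\B_b\cup\{ab\}$ contains $a$ or $b$, and therefore contains $\pk$. So $\pk$ has a finite basis, which is absurd. Hence $\pk$ is prime, and it is invariant by Lemma \ref{mixed}. By (iii), some pair $(\B,h)$ determines $\pk$. An invariant prime containing $\B\cup\B_h$ then contains $\pk$, whether or not it contains $h$. Thus $\B\cup\B_h$ is a finite basis of $\pk$, a contradiction.

If the last assertion fails, then by (i) there is a maximal counterexample $\ak$. It is neither $R$ nor prime, so there are $a,b\notin\ak$ with $ab\in\ak$. But then $\ak=\cl(\ak\cup\{a\})\cap\cl(\ak\cup\{b\})$ is a finite intersection of invariant primes after all.
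\end{proof}

\section{Generic bases of reflexive primes}
\label{sec-generic}

We now show that a reflexive prime is finitely generated up to symmetry after one orbit is inverted, and that the same localization makes the quotient flat over the coefficient ring. No hypothesis on the coefficient ring is needed. This allows us to use subrings of $R$ as coefficient rings in Section \ref{sec-finite}.

\subsection{Admissible actions}

Recall that a quasi-order $\le$ is a \emph{well-quasi-order} if every infinite sequence $s_1,s_2,\dots$ has terms $s_l\le s_m$ with $l<m$. Finite products of well-quasi-orders are well-quasi-orders. In a well-quasi-ordered set there is a finite subset such that every element lies above one of its members. Higman's lemma \cite{Hig} implies that the words over a finite alphabet are well-quasi-ordered by the subsequence relation.

\begin{definition}
An action of a monoid $\Gamma$ on a well-ordered set $(I,<)$ is \emph{admissible} if the following hold:
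\begin{enumerate}
\item every $\gamma\in\Gamma$ acts by a strictly increasing map;
\item the relation $i\mid i'$, defined by $i'\in\Gamma(i)$, is a well-quasi-order on $I$.
\end{enumerate}
\end{definition}

Let $J=\NN^d\times[c]$, with $J=[c]$ if $d=0$. The group $\Sym$ of finite permutations of $\NN$ and the monoid $\Inc$ of strictly increasing maps $\NN\to\NN$ act on $J$ by
\[
\pi(i_1,\dots,i_d,e)=(\pi(i_1),\dots,\pi(i_d),e).
\]
They act on $\NN\times J$ through the second factor. Let $\sigma$ act on $\NN\times J$ by $\sigma(t,j)=(t+1,j)$, and let $\langle\sigma\rangle$ be the monoid it generates. We give $\NN\times J$ the lexicographic order, which is a well-ordering.

\begin{lemma}
\label{admissible}
The action of $\Inc$ on $[n]\times J$ is admissible for every $n\in\NN$. So is the action of $\langle\sigma\rangle\times\Inc$ on $\NN\times J$.
\end{lemma}

\begin{proof}
All the maps involved are strictly increasing for the lexicographic order. Encode $(i_1,\dots,i_d)\in\NN^d$ as the word of length $\max_l i_l$ whose $m$-th letter is the set $\{l\in[d]\mid i_l=m\}$. Each $l\in[d]$ occurs in exactly one letter. Hence an embedding of the word of $(i_1,\dots,i_d)$ into the word of $(i_1',\dots,i_d')$ sends position $i_l$ to position $i_l'$ for every $l$, and it extends to an element of $\Inc$. By Higman's lemma, $\mid$ is a well-quasi-order on $\NN^d$. It remains to take products with the equality relations on $[c]$ and $[n]$, or with the usual order on $\NN$.
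\end{proof}

\subsection{Minimal elements}

Let $\Gamma$ act admissibly on $I$, and let it act on a ring $D$ by endomorphisms. Then $\Gamma$ acts on $D[x_i\mid i\in I]$ by $\gamma(x_i)=x_{\gamma(i)}$.

\begin{theorem}
\label{generic}
Let $\pk$ be a reflexive prime of $S=D[x_i\mid i\in I]$, and put $\pk_0=\pk\cap D$. There are a finite set $\B\subseteq\pk$ and an element $h\in S\setminus\pk$ with the following properties, where $\Sigma=\Sigma_\Gamma(h)$:
\begin{enumerate}
\item for each $f\in\pk$ there is $g\in\Sigma$ with $gf\in[\B]_\Gamma+\pk_0S$;
\item the ring $\Sigma^{-1}(S/\pk)$ is flat over $D/\pk_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $i\in I$, let $S_{<i}=D[x_l\mid l<i]$ and $S_{\le i}=S_{<i}[x_i]$. Degrees and coefficients of elements of $S_{\le i}$ are taken with respect to $x_i$. Let $\delta(i)$ be the least degree of an element of $\pk\cap S_{\le i}$ whose leading coefficient is not in $\pk$, and put $\delta(i)=\infty$ if there is no such element. We claim that
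\begin{equation}
\label{low-degree}
\text{if $r\in\pk\cap S_{\le i}$ and $\deg r<\delta(i)$, then all coefficients of $r$ lie in $\pk$.}
\end{equation}
Otherwise we could delete the leading terms of $r$ whose coefficients lie in $\pk$, and the result would contradict the definition of $\delta(i)$.

Put $I'=\{i\in I\mid\delta(i)<\infty\}$. On $I'$, the relation
\[
l\sqsubseteq i\quad\Longleftrightarrow\quad l\mid i\ \text{ and }\ \delta(l)\le\delta(i)
\]
is a well-quasi-order. Choose a finite set $G\subseteq I'$ such that every element of $I'$ lies above a member of $G$. For $l\in G$, choose $f_l\in\pk\cap S_{\le l}$ of degree $\delta(l)$ with leading coefficient $h_l\notin\pk$. Set
\[
\B=\{f_l\mid l\in G\}\quad\text{and}\quad h=\prod_{l\in G}h_l.
\]

Given $i\in I'$, pick $l\in G$ and $\gamma\in\Gamma$ with $\gamma(l)=i$ and $\delta(l)\le\delta(i)$. Put $g_i=\gamma(f_l)$ and $a_i=\gamma(h_l)$. As $\gamma$ is strictly increasing, $g_i$ lies in $\pk\cap S_{\le i}$. As $\pk$ is reflexive, $a_i\notin\pk$. So $g_i$ has degree $\delta(l)$ and leading coefficient $a_i$, which forces $\delta(l)=\delta(i)$. Note that $g_i\in[\B]_\Gamma$ and that $a_i$ divides $\gamma(h)\in\Sigma$. For $i\notin I'$, put $g_i=0$ and $a_i=1$. In both cases, division with remainder writes any $f\in S_{\le i}$ in the form
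\begin{equation}
\label{division}
a_i^ef=qg_i+r\quad\text{with }\ e\ge0,\quad q,r\in S_{\le i},\quad \deg r<\delta(i).
\end{equation}

(i) The statement is clear for $f\in\pk_0$. We prove it for $f\in\pk\cap S_{\le i}$ by transfinite induction on $i$. In \eqref{division} we have $r\in\pk$, so the coefficients of $r$ lie in $\pk\cap S_{<i}$ by \eqref{low-degree}. Each of them belongs to $D$ or to $S_{\le l}$ for some $l<i$. By induction, the statement holds for these coefficients, hence for $r$, and hence for $f$.

(ii) Inside the fraction field of $S/\pk$, let $A_{<i}$ be the ring generated by the image of $S_{<i}$ and the inverses of the $a_l$ with $l<i$. Define $A_{\le i}$ in the same way from $S_{\le i}$ and the $a_l$ with $l\le i$. By \eqref{division}, the powers $x_i^m$ with $0\le m<\delta(i)$ span $A_{\le i}$ over $A_{<i}[a_i^{-1}]$. By \eqref{low-degree}, they are linearly independent. Thus $A_{\le i}$ is flat over $A_{<i}$. Moreover, $A_{<i}$ is the increasing union of $D/\pk_0$ and the rings $A_{\le l}$ with $l<i$. Since an increasing union of flat modules is flat, transfinite induction shows that all $A_{\le i}$ are flat over $D/\pk_0$, and so is their union. The ring $\Sigma^{-1}(S/\pk)$ is a localization of this union.
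\end{proof}

If $D$ is Noetherian, we may add generators of $\pk_0$ to $\B$ and omit the term $\pk_0S$ in (i). We always do so.

\section{Finiteness of bases}
\label{sec-finite}

Throughout this section, $k$ is a Noetherian ring with an automorphism $\sigma$, and
\[
R=k[x_{t,j}\mid t\in\NN,\ j\in J].
\]
We extend $\sigma$ to $R$ by $\sigma(x_{t,j})=x_{t+1,j}$. The monoids $\Sym$ and $\Inc$ act on the index $j$ and fix $k$. Unless another monoid is named, the terms of Section \ref{sec-bases} refer to $\Pi=\langle\sigma\rangle\times\Sym$. Our aim is to solve Problem \ref{problem} for this action.

\begin{theorem}
\label{main}
The radical well-mixed ideals of $R$ satisfy the ascending chain condition. Each of them has a finite basis and is a finite intersection of invariant primes.
\end{theorem}

We record two consequences first. A difference algebra over $k$ is \emph{finitely generated} if it is generated as a $k$-algebra by the $\langle\sigma\rangle$-orbits of finitely many elements.

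\begin{corollary}
\label{Hrushovski}
Let $A$ be a finitely generated difference algebra over a difference field, or over a Noetherian ring with an automorphism. Then:
\begin{enumerate}
\item every ascending chain of radical well-mixed ideals of $A$ is eventually constant;
\item every radical well-mixed ideal of $A$ is a finite intersection of prime difference ideals;
\item $A$ has only finitely many minimal prime difference ideals.
\end{enumerate}
\end{corollary}

Since $\sigma$ need not be surjective on a difference field, this requires one more lemma. The proof is given in Section \ref{sec-field}.

\begin{corollary}
\label{Sym-primes}
In $k[x_j\mid j\in\NN^d\times[c]]$, the intersections of $\Sym$-invariant primes satisfy the ascending chain condition. In particular, so do the $\Sym$-invariant primes.
\end{corollary}

\begin{proof}
Let $\sigma$ be the identity on $k$, and apply Theorem \ref{main} to the ideals containing all differences $x_{t+1,j}-x_{t,j}$.
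\end{proof}

For $d=1$, all $\Sym$-invariant ideals satisfy the chain condition (see \cite{HS}). For $d\ge2$ this is false, and even a toric ideal need not be generated by finitely many orbits \cite[Example 5.6]{LR}. For arbitrary invariant closed subsets, the descending chain condition is known inside image closures of spaces of matrices with a fixed number of rows \cite{DEFM}. Corollary \ref{Sym-primes} needs no parametrization, but it concerns only closures of unions of irreducible invariant varieties.

We turn to the proof of Theorem \ref{main}. For $n\in\NN$, consider the truncation
\[
R_n=k[x_{t,j}\mid t\in[n],\ j\in J].
\]
Because $\sigma$ is bijective on $k$, it is injective on $R$, and
\begin{equation}
\label{polynomial}
R=\sigma(R)[x_{1,j}\mid j\in J],\qquad R_{n+1}=\sigma(R_n)[x_{1,j}\mid j\in J]
\end{equation}
are polynomial rings over the indicated subrings. Also, for $f\in R$ and $\pi\in\Inc$, there is $\gamma\in\Sym$ with $\pi(f)=\gamma(f)$. It follows that
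\begin{equation}
\label{Inc-reflexive}
\text{every $\Sym$-invariant ideal of $R$ or $R_n$ is $\Inc$-reflexive.}
\end{equation}
In particular, a $\Sym$-invariant prime that avoids $h$ is disjoint from $\Sigma_{\Inc}(h)$.

By Proposition \ref{criterion}, we have to find pairs that determine invariant primes. We begin with the reflexive ones.

\subsection{The reflexive case}

The following local-global result transfers flatness from two consecutive truncations to the whole ring.

\begin{proposition}
\label{local-global}
Let $\pk$ be a reflexive prime of $R$ with truncations $\pk_n=\pk\cap R_n$. Fix $n\in\NN$ and put
\[
\ak=\sum_{t\ge0}\sigma^t(\pk_{n+1})R,\qquad A=R/\ak.
\]
There is $u\in R_{n+1}\setminus\pk$ such that, for $U=\Sigma_{\Inc}(u)$, the composite
\[
A\xrightarrow{\ \sigma\ }A\longrightarrow U^{-1}A
\]
is flat.
\end{proposition}

\begin{proof}
Write $D_n=R_n/\pk_n$ and $D_{n+1}=R_{n+1}/\pk_{n+1}$. We regard $R_{n+1}$ as an $R_n$-algebra via $\sigma$, and $D_{n+1}$ as a $D_n$-algebra in the same way. Reflexivity gives $\pk_{n+1}\cap\sigma(R_n)=\sigma(\pk_n)$. By Lemma \ref{admissible}, \eqref{polynomial} and \eqref{Inc-reflexive}, we can apply Theorem \ref{generic}(ii) to $\pk_{n+1}$, with coefficient ring $\sigma(R_n)$, index set $\{1\}\times J$ and monoid $\Inc$. We obtain $u\in R_{n+1}\setminus\pk$ such that $U^{-1}D_{n+1}$ is flat over $D_n$.

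Now regard $R$ as an $R_n$-algebra via the inclusion. By \eqref{polynomial}, the map
\[
R\otimes_{R_n}R_{n+1}\longrightarrow R,\qquad a\otimes b\longmapsto\sigma(a)b,
\]
is an isomorphism. Since $\ak=\sigma(\ak)R+\pk_{n+1}R$, it induces an isomorphism $A\otimes_{R_n}D_{n+1}\cong A$. Both tensor factors are $D_n$-algebras, because $\pk_n\subseteq\pk_{n+1}\subseteq\ak$ and $\sigma(\pk_n)\subseteq\pk_{n+1}$. Therefore
\[
U^{-1}A\cong A\otimes_{D_n}U^{-1}D_{n+1}.
\]
Under this isomorphism, the composite in the statement is $a\mapsto a\otimes1$. It is a base change of the flat map $D_n\to U^{-1}D_{n+1}$, and so it is flat.
\end{proof}

Flatness enters through the going-down theorem \cite[Theorem 9.5]{Ma}. It says that if $\varphi\colon A\to A'$ is flat, $Q$ is a prime of $A'$, and $P\subseteq\varphi^{-1}(Q)$ is a prime of $A$, then $P=\varphi^{-1}(Q')$ for some prime $Q'\subseteq Q$. No Noetherian hypothesis is involved.

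\begin{lemma}
\label{going-down}
Let $\sigma$ be an endomorphism of a ring $A$, and let $U\subseteq A$ be a multiplicative set such that $A\xrightarrow{\sigma}A\to U^{-1}A$ is flat. Let $\qk$ be a prime with $\sigma(\qk)\subseteq\qk$ and $\qk\cap U=\emptyset$. Then there are primes
\[
\qk=\qk_0\supseteq\qk_1\supseteq\qk_2\supseteq\cdots
\]
with $\sigma^{-1}(\qk_{t+1})=\qk_t$ for all $t\ge0$.
\end{lemma}

\begin{proof}
The preimage of the prime $U^{-1}\qk$ under the flat map is $\sigma^{-1}(\qk)$, and this contains $\qk$. By going-down, there is a prime $\qk_1\subseteq\qk$ with $\sigma^{-1}(\qk_1)=\qk$. Then
\[
\sigma(\qk_1)\subseteq\sigma(\qk)\subseteq\qk_1\quad\text{and}\quad\qk_1\cap U=\emptyset.
\]
So $\qk_1$ satisfies the same hypotheses as $\qk$, and the step can be repeated.
\end{proof}

\begin{proposition}
\label{reflexive}
Every reflexive prime $\pk$ of $R$ is determined by some pair $(\B,h)$.
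\end{proposition}

\begin{proof}
Put $\Gamma=\langle\sigma\rangle\times\Inc$. By \eqref{Inc-reflexive}, the prime $\pk$ is $\Gamma$-reflexive. Theorem \ref{generic}(i), with coefficient ring $k$, gives a finite set $\B_0\subseteq\pk$ and $h_0\notin\pk$ such that
\begin{equation}
\label{global-generic}
\text{for each $f\in\pk$ there is $g\in\Sigma_\Gamma(h_0)$ with $gf\in[\B_0]_\Gamma$.}
\end{equation}
Choose $n$ with $\B_0\subseteq R_{n+1}$, and take $\ak$, $u$ and $U$ from Proposition \ref{local-global}. Since $\pk_{n+1}$ is $\Inc$-invariant, we have $[\B_0]_\Gamma\subseteq\ak$.

Next, apply Theorem \ref{generic}(i) to the prime $\pk_{n+1}$ of $R_{n+1}$, with coefficient ring $k$ and monoid $\Inc$. This gives a finite set $\B\subseteq\pk_{n+1}$ and $h_1\in R_{n+1}\setminus\pk$ such that every element of $\pk_{n+1}$ is multiplied into $[\B]_{\Inc}$ by some element of $\Sigma_{\Inc}(h_1)$. We claim that $(\B,h)$ determines $\pk$, where $h=h_0h_1u$.

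Let $\qk$ be an invariant prime with $\B\subseteq\qk$ and $h\notin\qk$. By \eqref{Inc-reflexive}, it contains $[\B]_{\Inc}$ and is disjoint from $\Sigma_{\Inc}(h_0)$, $\Sigma_{\Inc}(h_1)$ and $U$. Hence $\qk$ contains $\pk_{n+1}$, and therefore $\ak$. Applying Lemma \ref{going-down} to $\qk/\ak$, we find primes
\[
\qk=\qk_0\supseteq\qk_1\supseteq\qk_2\supseteq\cdots\supseteq\ak
\]
of $R$ with $(\sigma^s)^{-1}(\qk_s)=\qk$ for all $s\ge0$. They need not be $\Sym$-invariant, but this will not matter. For $\pi\in\Inc$ we have $\pi(h_0)\notin\qk$. Thus $\sigma^s\pi(h_0)\notin\qk_s$, and so
\[
\sigma^s\pi(h_0)\notin\qk_t\quad\text{for all }\ t\ge s.
\]

Finally, let $f\in\pk$, and choose $g$ as in \eqref{global-generic}. It is a finite product of elements $\sigma^s\pi(h_0)$, so $g\notin\qk_t$ for $t\gg0$. As $gf\in\ak\subseteq\qk_t$, we get $f\in\qk_t\subseteq\qk$.
\end{proof}

\subsection{The general case}

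A prime that is not reflexive is controlled by its preimage under $\sigma$, which is strictly larger.

\begin{lemma}
\label{non-reflexive}
Let $\pk$ be an invariant prime of $R$. If $\pk'=\sigma^{-1}(\pk)$ has a finite basis, then some pair determines $\pk$.
\end{lemma}

\begin{proof}
By \eqref{polynomial}, we may view $R$ as a polynomial ring over $\sigma(R)$ with index set $\{1\}\times J$. We have $\pk\cap\sigma(R)=\sigma(\pk')$. Theorem \ref{generic}(i), for the monoid $\Inc$, gives a finite set $\B\subseteq\pk$ and $h\notin\pk$ such that each $f\in\pk$ satisfies
\begin{equation}
\label{relative}
gf\in[\B]_{\Inc}+\sigma(\pk')R\quad\text{for some }\ g\in\Sigma_{\Inc}(h).
\end{equation}
Let $\B'$ be a finite basis of $\pk'$. Then $\sigma(\B')\subseteq\pk$, and we show that $(\B\cup\sigma(\B'),h)$ determines $\pk$.

Let $\qk$ be an invariant prime that contains $\B\cup\sigma(\B')$ and avoids $h$. Since $\sigma$ commutes with $\Sym$, the prime $\sigma^{-1}(\qk)$ is invariant. It contains $\B'$, so it contains $\pk'$. Thus $\sigma(\pk')\subseteq\qk$. By \eqref{Inc-reflexive}, the prime $\qk$ also contains $[\B]_{\Inc}$ and is disjoint from $\Sigma_{\Inc}(h)$. Now \eqref{relative} yields $\pk\subseteq\qk$.
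\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We verify condition (iii) of Proposition \ref{criterion}. Let $\pk$ be an invariant prime such that every radical well-mixed ideal strictly containing $\pk$ has a finite basis. If $\sigma^{-1}(\pk)=\pk$, then $\pk$ is reflexive and Proposition \ref{reflexive} applies. Otherwise $\sigma^{-1}(\pk)$ is an invariant prime strictly containing $\pk$. It has a finite basis, and Lemma \ref{non-reflexive} applies.
\end{proof}

\subsection{Arbitrary difference fields}
\label{sec-field}

In this subsection $d=0$, so that $\Pi$ acts through $\langle\sigma\rangle$. For a difference field $K$, write $K\{x\}=K[x_{t,j}\mid t\in\NN,\ j\in[c]]$. Recall that $K$ has an \emph{inversive closure} $K^*$ (see \cite[Chapter 2]{Co}). This is a difference field containing $K$ on which $\sigma$ is bijective, and it is the union of the subfields $K_t=\sigma^{-t}(K)$ for $t\ge0$.

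\begin{lemma}
\label{lift}
Every prime difference ideal of $K\{x\}$ is the contraction of a prime difference ideal of $K^*\{x\}$.
\end{lemma}

\begin{proof}
Put $S_t=K_t\{x\}$. Then $S_{t+1}$ is a free $S_t$-module, $\sigma(S_{t+1})\subseteq S_t$, and $K^*\{x\}=\bigcup_tS_t$. It is enough to lift a prime difference ideal $\qk$ of $S_t$ to one of $S_{t+1}$, for then we can take the union of the successive lifts.

The prime $Q=\{f\in S_{t+1}\mid\sigma(f)\in\qk\}$ satisfies $Q\cap S_t\supseteq\qk$. By going-down, there is a prime $\qk'\subseteq Q$ with $\qk'\cap S_t=\qk$. It is a difference ideal, because $\sigma(\qk')\subseteq\sigma(Q)\subseteq\qk\subseteq\qk'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Hrushovski}]
The algebra $A$ is a quotient of a difference polynomial ring in finitely many difference variables. The radical well-mixed ideals of $A$ correspond to those of the polynomial ring that contain the kernel. So it suffices to prove (i) for the polynomial ring.

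Over a Noetherian ring with an automorphism, this is Theorem \ref{main} with $d=0$. Over a difference field $K$, Lemmas \ref{mixed} and \ref{lift} show that each radical well-mixed ideal $\ak\subseteq K\{x\}$ is the contraction of $\cl(\ak K^*\{x\})$. Hence a strictly ascending chain in $K\{x\}$ gives one in $K^*\{x\}$, and the latter is finite by Theorem \ref{main}.

Statement (ii) follows from (i) and Proposition \ref{criterion}. For (iii), write $\cl(0)=\pk_1\cap\dots\cap\pk_m$ with prime difference ideals $\pk_l$. Every prime difference ideal contains this intersection, and so it contains some $\pk_l$.
\end{proof}

\section{Two commuting endomorphisms}
\label{sec-two}

Theorem \ref{generic} also applies to several commuting shifts, so one may wonder whether Corollary \ref{Hrushovski} extends to partial difference rings. We show that it does not, already for binomial ideals.

Let $K$ be a field and $R=K[x_{i,j}\mid i,j\ge0]$. Let $\Pi$ be generated by the $K$-algebra endomorphisms $\sigma_1(x_{i,j})=x_{i+1,j}$ and $\sigma_2(x_{i,j})=x_{i,j+1}$. For $t\ge2$, put
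\[
f_t=x_{0,t}x_{t,0}-x_{1,t-1}x_{t-1,1}.
\]

\begin{theorem}
\label{two-shifts}
The chain
\[
\cl(f_2)\subseteq\cl(f_2,f_3)\subseteq\cl(f_2,f_3,f_4)\subseteq\cdots
\]
is strictly increasing. Moreover, infinitely many invariant primes are minimal among those containing $f_2$.
\end{theorem}

\begin{proof}
Define $\varphi\colon R\to K[z_s,w_s\mid s\ge0]$ by $\varphi(x_{i,j})=z_{i+j}w_{i+j}^{\,i}$, and put $\pk=\ker\varphi$. This lattice ideal is generated by the sets
\[
\pk^{(s)}=\pk\cap K[x_{i,j}\mid i+j=s],\qquad s\ge0.
\]
Each $\pk^{(s)}$ is spanned by differences of monomials with the same image under $\varphi$. We have $f_s\in\pk^{(s)}$, and $\sigma_l(\pk^{(s)})\subseteq\pk^{(s+1)}$ for $l=1,2$.

For $t\ge3$, define $\varphi_t$ on $R$ by $\varphi_t(x_{i,j})=\varphi(x_{i,j})$ if $i+j<t$ or $(i,j)\in\{(0,t),(t,0)\}$, and by $\varphi_t(x_{i,j})=0$ otherwise. The images of $x_{0,t}$ and $x_{t,0}$ are algebraically independent. So the prime $\qk_t=\ker\varphi_t$ is generated by the sets $\pk^{(s)}$ with $s<t$ and the variables that $\varphi_t$ sends to zero.

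We check that $\qk_t$ is invariant. The only case that is not immediate is the inclusion $\sigma_l(\pk^{(t-1)})\subseteq\qk_t$. Let $m-m'\in\pk^{(t-1)}$ be a difference of distinct monomials. Then $\sigma_l(m)$ and $\sigma_l(m')$ are distinct and have the same image under $\varphi$. A power of $x_{0,t}$ or of $x_{t,0}$ is the only monomial with its image under $\varphi$, so neither of them is such a power. On the other hand, $\sigma_1(R)$ does not involve $x_{0,t}$, and $\sigma_2(R)$ does not involve $x_{t,0}$. Hence each of $\sigma_l(m)$ and $\sigma_l(m')$ is divisible by some $x_{i,t-i}$ with $0<i<t$, and both lie in $\qk_t$.

Now $f_s\in\qk_t$ for $2\le s<t$, whereas $\varphi_t(f_t)\ne0$. So $f_t\notin\cl(f_2,\dots,f_{t-1})$, which proves the first assertion.

By Zorn's lemma, each $\qk_t$ contains an invariant prime that is minimal among those containing $f_2$. If there were only finitely many such primes, one of them, say $\qk$, would lie in infinitely many $\qk_t$. Then $\qk$ would contain no variable, since $x_{i,j}\notin\qk_t$ for $t>i+j$. The lattice of $\pk$ is generated by the exponent vectors of the shifts of $f_2=x_{0,2}x_{2,0}-x_{1,1}^2$, so these shifts generate $\pk$ once all variables are inverted (see Example \ref{lattices}). This would give $\pk\subseteq\qk\subseteq\qk_t$ for some $t$, contradicting $f_t\in\pk\setminus\qk_t$.
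\end{proof}

The lattice in this proof has a finite equivariant generating set but no finite equivariant Markov basis, since every finite subset of $\pk$ lies in $\qk_t$ for $t\gg0$. Letting further endomorphisms act as the identity, we obtain a counterexample for any number $m\ge2$ of commuting endomorphisms. Together with Corollary \ref{Hrushovski}, this shows that the basis theorem for radical well-mixed ideals holds for $m\ge1$ commuting endomorphisms exactly when $m=1$.

\end{document}
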